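# Minimum $k$-Cut in $(k-1)$-Clique Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge4$, we find a minimum $k$-cut of a simple $n$-vertex graph with the same running-time exponent as the best known algorithm for detecting a $(k-1)$-clique. This exponent is $\omega k/3+O(1)$, and it is at most $(3k-2)/4$ with current bounds on matrix multiplication. The previous best exponent was $6k/7-O(1)$. Any further improvement would also improve clique detection.

For polynomially bounded weights, we show that Minimum $k$-Cut is equivalent to Minimum-Weight $(k-1)$-Clique, up to polylogarithmic factors. This improves the $\tilde O(n^{k-1})$ bound for weighted graphs for every $k\ge4$.

## 1. Introduction

A *$k$-cut* is a partition of the vertices of a graph into $k$ nonempty *sides*. Its weight is the total weight of the edges joining different sides. The minimum weight is denoted $\lambda_k$.

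Throughout, $k$ is fixed. Hidden constants may depend on $k$, and $\tilde O$ hides factors $(\log n)^{O_k(1)}$. Input weights are positive integers bounded by $n^{O(1)}$, and simple graphs are unweighted. Our algorithms are randomized and correct with high probability.

### Previous results

For weighted graphs, Karger and Stein [KS] obtained time $\tilde O(n^{2k-2})$, and Gupta, Lee and Li [GLL] obtained $n^{(2\omega/3+o(1))k}$. Gupta, Harris, Lee and Li [GHLL] reached $\tilde O(n^k)$. The best known bound is Vaughn's $\tilde O(n^{k-1})$ [Va].

For simple graphs, He and Li [HL] obtained $n^{(1-\delta)k+O(1)}$ for some $\delta>0$, and suggested that $n^{\omega k/3+O(1)}$ may be the right answer. Li and Vaughn [LV] obtained the exponent
$$1+(6k-6)\frac{k-1.749614}{7k-10}=\frac67k-O(1)\qquad(k\ge6).$$
For $k=3,4,5$, the best known exponents are $2$, $14/5$ and $4$ [Va]. The slope $6/7$ comes from an algorithm for small $\lambda_k$, so faster matrix multiplication does not change it.

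### New results

Put $r=k-1$, and write $r=r_1+r_2+r_3$ with integers $r_1\le r_2\le r_3\le r_1+1$. Let
$$\Phi(r)=\omega(r_1,r_2,r_3)$$
be the exponent of multiplying an $n^{r_1}\times n^{r_2}$ matrix by an $n^{r_2}\times n^{r_3}$ matrix. It is the best known exponent for detecting an $r$-clique [NP, EG].

**Theorem 1 (simple graphs).** Let $k\ge4$. Minimum $k$-Cut on simple graphs reduces, in time $\tilde O(n^{r_2+r_3})$, to $\tilde O(1)$ instances of triangle detection in unweighted tripartite graphs with parts of sizes at most $n^{r_1},n^{r_2},n^{r_3}$. Hence, for every $\eta>0$, it can be solved in time
$$O\big(n^{\Phi(k-1)+\eta}\big).$$

Recent work gives $\Phi(3)=\omega\le9/4$ [OAI], as well as $\Phi(4)\le25/8$ and $\Phi(5)=4$ [Uz, Corollary 1.2]. Since $\Phi(r+3)\le\Phi(r)+\omega$, we obtain the exponents below. Our proofs do not use these numerical bounds.

| $k$ | Previous best, as stated | Theorem 1 with the matrix bounds used in [LV] | Theorem 1 with [OAI, Uz] |
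|---|---|---|---|
| 4 | 2.8 [Va] | 2.372 | **2.25** |
| 5 | 4 [Va] | 3.251 | **3.125** |
| 6 | 4.985 [LV] | 4.086 | **4** |
| 7 | 5.847 [LV] | 4.743 | **4.5** |
| 10 | 8.426 [LV] | 7.115 | **6.75** |
| large | $6k/7-O(1)$ [LV] | $0.791k+O(1)$ | $(3k-2)/4$ |

**Theorem 2 (weighted graphs).** Let $k\ge3$, and let $\Delta$ be the maximum weighted degree. Minimum $k$-Cut reduces, in time $\tilde O(n^2)$, to $\tilde O(1)$ instances of Minimum-Weight $(k-1)$-Clique. Each instance has $O(n)$ vertices and integer edge weights of absolute value $\tilde O(\Delta)$.

**Corollary 3.** Let $k\ge4$.

1. Weighted Minimum $k$-Cut can be solved in time $\tilde O(n^{k-1-\varepsilon_T\lfloor(k-1)/3\rfloor})$, where $\varepsilon_T>0$ is the constant in [AV, Corollary 39].
2. It can also be solved in time $O(\Delta\, n^{\Phi(k-1)+\eta})$, for every $\eta>0$.

Known reductions go in the opposite direction; we recall them in Section 8. They show that improving the exponent in Theorem 1, for any $k$, would improve $(k-1)$-clique detection. They also make Theorem 2 an equivalence, and make Minimum 4-Cut on simple graphs equivalent to triangle detection.

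We do not improve the case $k=3$, and we do not optimize logarithmic factors.

### Method and credit

We construct $\tilde O(n)$ vertex sets of small boundary, called *pieces*, and group them into $\tilde O(n)$ lists of polylogarithmic length. We show that the sides of a minimum $k$-cut are short signed sums of pieces from only $k$ lists. The reason is that each list we need accounts for nearly $\lambda_k/k$ of the cut's weight.

A second argument merges two of the lists, leaving $k-1$. The cut weight is a quadratic form, so choosing the best combination is a weighted clique problem. In a simple graph, either almost all sides are singletons, or two of the choices range over only $\tilde O(n/\lambda_k)$ options. That saving is enough to remove the weights.

Several ingredients come from earlier work:

- Thresholding a tree cut-sparsifier, and perturbing weights to obtain a light side, come from [LV].
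- Combining a spanning tree with matrix multiplication comes from [GLL].
- Merging singleton sides into larger ones is the border-and-island idea of [HL].
- Lemma 11 uses a degree argument in the style of [KT].

The main new steps are Lemmas 4(b), 6, 7, 9 and 10.

## 2. Preliminaries

Let $G=(V,E,w)$ have $n\ge k\ge3$ vertices. Write $w(X,Y)$ for the weight between disjoint sets $X,Y$, and call $d(X)=w(X,V\setminus X)$ the *boundary* of $X$. Put $\lambda=\lambda_k$.

A *labeling* is a map $\phi:V\to[k]$. Its weight $w(\phi)$ is the weight of its *cut edges*, those whose ends have different labels. A $k$-cut is a surjective labeling. A partition into more than $k$ parts can be merged into a $k$-cut without increasing its weight.

We argue by induction on $k$; the case $k=2$ takes $\tilde O(n^2)$ time by (T2) below. In recursive calls, logarithms and error probabilities refer to the original $n$.

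We may assume that $G$ is connected. If it has at least $k$ components, then $\lambda=0$. If it has between $2$ and $k-1$ components, some optimum splits each component separately into at most $k-1$ parts, so $O(1)$ recursive calls suffice.

### Cited tools

**(T1) Cut hierarchy** [RST, Pe, LRW]. In time $\tilde O(|E|)$ one can compute, with high probability, a laminar family $\mathcal T$ in which each vertex belongs to $O(\log n)$ sets, with the following property. Every demand $b:V\to\mathbb R$ with $b(V)=0$ and $|b(C)|\le d(C)$ for all $C\in\mathcal T$ can be routed in $G$ with congestion $\alpha=\log^{O(1)}n$.

Add $V$ and the singletons to $\mathcal T$. We use this consequence:

> Every $S\subseteq V$ is a symmetric difference of members of $\mathcal T$ whose boundaries sum to at most $\alpha\,d(S)$.

Indeed, view $\mathcal T$ as a tree with capacity $d(C)$ on the edge above $C$. A maximum flow in this tree from the leaves in $S$ to the other leaves defines a demand as above. Its value is therefore at most $\alpha d(S)$. Take the sets below the edges of a corresponding minimum cut, together with $V$ if necessary.

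**(T2) Gomory–Hu trees** [AKL+]. A Gomory–Hu tree of a weighted graph can be computed with high probability in time $\tilde O(n^2)$.

**(T3) Tree packing** [CQX, Qu], in the form stated in [LV, Section 3.1]. There are weights $y_T\ge0$ on spanning trees, of total $\tau$, and slacks $z_e\ge0$, such that
$$\sum_{T\ni e}y_T\le w(e)+z_e,\qquad (k-1)\tau\ge\lambda/4+z(E).$$
A tree can be sampled with probability $y_T/\tau$ in time $\tilde O(|E|)$. Consequently, for every edge set $F$,
$$\mathbb E\,|T\cap F|\le(k-1)\big(1+4w(F)/\lambda\big).$$

**(T4) Counting cuts** [GHLL]. There are $O(n)$ sets $S$ with $d(S)<2\lambda/k$, and there are $O(n^k)$ minimum $k$-cuts.

### Parameters

Put $\epsilon=1/(10k^2)$. We assume that we know a number $\theta$ with
$$(1-2\epsilon)\lambda/k\le\theta\le(1-\epsilon)\lambda/k,$$
and we put $\theta'=k\theta/(k-1)$. Then
$$(1+\epsilon)k\theta<\lambda\le(1+3\epsilon)k\theta. \tag{1}$$
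Since $3\epsilon k+\epsilon<1/(k-1)$, it follows that
$$\lambda<(k-1)\theta+(\theta'-\epsilon\theta)<(k+1)\theta. \tag{2}$$

To justify the assumption, try the $O(\log n)$ powers of $1+\epsilon$ between $1/(2k)$ and $\Delta$. For a correct $\theta$, the algorithm below succeeds with constant probability. Make $O(\log n)$ trials for each value, abandoning any trial that would exceed the stated size, weight or time bounds. Return the lightest $k$-cut found.

### Connectivity classes

For $X\subseteq V$ and $t>0$, call two vertices of $X$ equivalent if no cut of $G[X]$ of weight less than $t$ separates them. The equivalence classes are the *$t$-classes* of $X$.

The *base classes* are the $\theta'$-classes of $V$. Fix one *base vertex* in each. The *classes of $X$* are its $\theta$-classes.

**Lemma 4.**

(a) There are at most $k-1$ base classes. Every set $S$ with $d(S)<\theta'$ is a union of base classes. In particular, a nonempty set without a base vertex has boundary at least $\theta'$.

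(b) Every $X\subseteq V$ has $N=O(1+d(X)/\theta)$ classes. Each has boundary at most $d(X)+N\theta$.

*Proof.* (a) Suppose $k$ vertices lie in different base classes. Start with the trivial partition. While two of these vertices share a part, refine the partition by a cut of weight less than $\theta'$ separating them. After at most $k-1$ steps there are at least $k$ parts. The weight is less than $(k-1)\theta'=k\theta<\lambda$, a contradiction. The other statements follow from the definition.

(b) Take a Gomory–Hu tree of $G[X]$, with edges of weight zero if $G[X]$ is disconnected. Contract its edges of weight at least $\theta$. The nodes of the resulting tree are the classes, and each tree edge defines a cut of $G[X]$ of weight less than $\theta$. Every edge of $G[X]$ leaving a class $Q$ lies in the cut of a tree edge incident to $Q$. This proves the boundary bound.

Assume $N>k$. Call $Q$ *loaded* if $w(Q,V\setminus X)\ge\epsilon\theta$. At most $d(X)/(\epsilon\theta)$ classes are loaded.

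There are fewer than $k-1$ unloaded leaves. Otherwise, making $k-1$ of them separate sides would give a $k$-cut of weight less than $(k-1)(1+\epsilon)\theta<\lambda$.

There is also no path of $k-1$ unloaded nodes of degree two. These nodes would be incident to only $k$ tree edges. Making them separate sides would give a $k$-cut of weight less than $k\theta+(k-1)\epsilon\theta<\lambda$.

A tree has fewer nodes of degree at least three than leaves. Thus $O(1+d(X)/\theta)$ nodes are loaded or have degree other than two. The other nodes form at most that many paths, each with fewer than $k-1$ nodes. ∎

## 3. An order and a hierarchy

Given a linear order on $V$, an *interval* is a set of consecutive vertices. A *run* of a labeling is a maximal interval on which it is constant.

**Lemma 5.** There are $h=O(1)$ and $L=\tilde O(1)$, with $L\ge k$, for which the following holds. In time $\tilde O(n^2)$ we can sample an order on $V$ and a laminar family $\mathcal H\ni V$ of nonempty sets, called *clusters*, and compute the classes of all clusters. For any fixed minimum $k$-cut $\phi$, with probability at least $1/2$:

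- **(A)** Each vertex lies in at most $L$ clusters, and each cluster has at most $L$ classes. Each cluster, and each class of a cluster, has boundary at most $L\theta$ and is a union of at most $L$ intervals.
- **(B)** $\phi$ has at most $h$ runs.
- **(C)** There are at most $L$ *marked* clusters such that vertices lying in exactly the same marked clusters have the same label.

*Proof.* Compute $\mathcal T$ by (T1), and let $\mathcal H_0$ consist of its members of boundary at most $2\alpha k\theta$. By Lemma 4(b), each has $\tilde O(1)$ classes, all of boundary $\tilde O(\theta)$. Since $\sum_{C\in\mathcal H_0}|C|^2=\tilde O(n^2)$, all classes can be computed in the stated time by (T2). We amplify each call by repeating it $O(\log n)$ times and taking the majority partition.

For the analysis, express each side of $\phi$ as a symmetric difference as in (T1). Mark the sets used, and also $V$. Each has boundary at most $\alpha\lambda$, so it belongs to $\mathcal H_0$. Their boundaries sum to at most $2\alpha\lambda$, so $O(\alpha)$ of them have boundary at least $\theta$. By Lemma 4(a), there are at most $2^{k-1}$ others.

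Independently, sample a spanning tree by (T3), and order $V$ by depth-first preorder. The tree paths between consecutive vertices use each tree edge at most twice. Hence a partition cutting $j$ tree edges has at most $2j+1$ runs.

It follows that the expected number of runs of $\phi$ is $O(1)$. Likewise, the expected total number of intervals needed for all classes of all marked sets is $\tilde O(1)$. For suitable $h$ and $L$, Markov's inequality bounds these two numbers by $h$ and $L$ with probability at least $3/4$.

Let $\mathcal H$ consist of $V$ and those members of $\mathcal H_0$ whose classes need at most $L$ intervals in total. On the good event it contains every marked set. Taking $L$ large enough gives (A)–(C). ∎

From now on, assume (A). A labeling satisfying (B) and (C) is called *regular*. Merging labels preserves regularity.

We tabulate the two-dimensional prefix sums of the weighted adjacency matrix in the sampled order. The weight between two disjoint intervals is then available in $O(1)$ time.

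## 4. The structure of regular labelings

### 4.1 Pieces

Nothing in this subsection depends on a labeling. The *children* of a cluster are its maximal proper subclusters; they need not cover it. Put
$$\gamma=\epsilon\theta/(2L^2).$$

Two children $C,C'$ of a cluster $A$ are *linked* if at least one of the following holds:

- $w(C,C')\ge\gamma$;
- some interval meets both of them and meets at most $L$ children of $A$.

A child $C$ of $A$ is *special* if it contains a base vertex or satisfies $w(C,V\setminus A)\ge\gamma$.

A cluster has at most $L\theta/\gamma$ links of the first kind. It has at most $2L^2$ of the second kind: from each of its intervals, scan left and right until $L$ siblings have been met. A cluster has at most $k+L\theta/\gamma$ special children. All these bounds are $\tilde O(1)$, and all links and special children can be computed in time $\tilde O(n^2)$.

Let $x$ be a cluster. For each cluster $B\supseteq x$, declare the following clusters *visible from $x$*:

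- **(V1)** $B$, and its siblings within link distance $2h$ of $B$;
- **(V2)** the children of $B$ within link distance $2h$ of a special child of $B$.

Since $h=O(1)$, only $\tilde O(1)$ clusters are visible from $x$.

Let $\mathcal A(x)$ be the Boolean algebra of subsets of $V$ generated by the classes of the visible clusters. It contains every visible cluster. An edge leaving a set in $\mathcal A(x)$ must leave a generator, so every set in $\mathcal A(x)$ has boundary $\tilde O(\theta)$.

The *cells* of $x$ are the maximal intervals on which membership in every generator is constant. There are $\tilde O(1)$ cells, and every set in $\mathcal A(x)$ is a union of cells. Let $\Gamma(x)$ be the set of first vertices of the cells.

A *piece at $x$* is a set $X\in\mathcal A(x)$ of the form
$$X=\big(A\setminus(C_1\cup\dots\cup C_t)\big)\cap Y, \tag{3}$$
where $0\le t\le k$, the clusters $A,C_1,\dots,C_t$ are visible from $x$, and $Y$ is a union of at most $h$ intervals.

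Each cell contained in $X$ lies in one maximal interval of $Y$. We may shrink each such interval to the span of these cells, or discard it if there are none, without changing $X$. Thus we may assume that the intervals of $Y$ are unions of cells. It follows that there are $\tilde O(1)$ pieces at $x$, and that they can be listed in time $\tilde O(1)$.

### 4.2 Tips and anchors

In the rest of this section, $\phi$ is any regular labeling of weight at most $\lambda$. It need not be surjective.

Let $A$ be a cluster. At most $L$ of its children contain a marked cluster. By (C), all vertices of $A$ outside these children have a common label. Call this label $\ell(A)$, choosing it arbitrarily if there are no such vertices.

A child of $A$ is *active* if it contains a vertex whose label differs from $\ell(A)$. There are at most $L$ active children. Let $A^\circ$ be $A$ minus its active children. Every vertex of $A^\circ$ has label $\ell(A)$.

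Call $A$ *open* if $A=V$, or if the cut edges with both ends in $A$ weigh at least $\theta$. Otherwise call it *closed*. Three facts are immediate:

- A cluster containing an open cluster is open.
- Every open cluster other than $V$ is active, since it carries more than one label.
- The labeling is constant on each class of a closed cluster.

For an open cluster $A$, its *groups* are the connected components of the link graph induced on its active children. We identify a group with the union of its members.

If a run has a label other than $\ell(A)$, all children of $A$ that it meets are active. There are at most $L$ of them, so they are pairwise linked. The active children are therefore covered by at most $h$ cliques of the link graph. A shortest path within a group uses at most two nodes from each clique. Hence $A$ has at most $h$ groups, each of diameter less than $2h$.

A group $K$ of $A$ is *free* if it has no special member. In that case, each member sends less than $\gamma$ weight out of $A$, and less than $\gamma$ to each active child outside $K$. Thus
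$$w\big(K,V\setminus(K\cup A^\circ)\big)\le(L+L^2)\gamma\le\epsilon\theta. \tag{4}$$
The set $U_K=\{v\in K:\phi(v)\ne\ell(A)\}$ is nonempty and has no base vertex, so $d(U_K)\ge\theta'$. Together with (4), this gives
$$w\big(U_K,(K\cup A^\circ)\setminus U_K\big)\ge\theta'-\epsilon\theta\ge\theta. \tag{5}$$
All edges counted in (5) are cut edges.

We define two kinds of *tips*:

- A *group tip* is a free group with no open member.
- A *cluster tip* is an open cluster with no open child and no free group. We regard it as its own only member.

Choose any one member of each tip as its *anchor*.

**Lemma 6.**

(a) Every open cluster contains an anchor. Every free group has a member containing an anchor.

(b) The tips are pairwise disjoint. If an open cluster $A$ has a free group, then $A^\circ$ meets no tip.

(c) The number of tips is at most $\max\{1,w(\phi)/\theta\}$, and hence at most $k$. If it equals $k$, all tips are cluster tips different from $V$.

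*Proof.* (a) A minimal open cluster either is a cluster tip or has a free group, which is then a group tip. This proves the first statement. A free group either is a tip or has an open member, which proves the second.

(b) We use one observation. If a member $C$ of a tip contains an open cluster $A$, then $C$ is open. It is therefore a cluster tip, and since it has no open child, $A=C$.

Different tips have different members, because an open member is its own tip and a closed member determines its group. Suppose $C\subsetneq C'$ are members of tips. The parent of $C$ is open and lies in $C'$, so it equals the cluster tip $C'$. But $C$ is open or belongs to a free group, contradicting the definition of a cluster tip. By laminarity, the tips are disjoint.

Now let $A$ have a free group, and let $C$ be a member of a tip with $C\cap A\ne\emptyset$. Since $A$ is not a cluster tip, the observation gives $C\subsetneq A$. The child of $A$ containing $C$ is either $C$ itself or contains the open parent of $C$. In both cases that child is active, so $C\cap A^\circ=\emptyset$.

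(c) If $V$ is a tip, it is the only one. Otherwise, assign to each cluster tip the cut edges inside it, and to each group tip the edges counted in (5).

By (b), an assigned edge has one end in its tip, and its other end is in the same tip or in no tip. So no edge is assigned twice. Each tip receives weight at least $\theta$, and each group tip receives at least $\theta'-\epsilon\theta$. The claims follow from (2). ∎

### 4.3 The decomposition

**Lemma 7.** There is a constant $b$ with the following property. For any choice of anchors and any label $c$, the indicator of $S_c=\phi^{-1}(c)$ is a signed sum of at most $b$ indicators of pieces at anchors. Consequently, every run of $\phi$ starts at a vertex of $\Gamma(x)$ for some anchor $x$.

*Proof.* The diameter bound on groups gives two visibility facts:

- By (V2), all members of a non-free group of $A$ are visible from every anchor contained in $A$.
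- By (V1), all members of any group are visible from every anchor contained in one of its members.

By Lemma 6(a), every group of an open cluster $A$ is therefore visible, together with $A$, from some anchor.

Associate with each open cluster the nonempty set of anchors it contains. These sets form a laminar family on at most $k$ elements, so fewer than $2k$ different sets occur. The open clusters with a given set form a chain
$$A_0\supset A_1\supset\dots\supset A_t.$$
For $j<t$, the cluster $A_{j+1}$ is the only open child of $A_j$, since another open child would contain another anchor.

For an open cluster $A$, let $A^-$ be $A$ minus its open children. These sets partition $V$. Within one chain, $A_0^-\cup\dots\cup A_{t-1}^-=A_0\setminus A_t$. It therefore suffices to represent $S_c\cap(A_0\setminus A_t)$ and $S_c\cap A_t^-$ by $O(1)$ pieces.

*The set $S_c\cap(A_0\setminus A_t)$.* Fix an anchor $x\subseteq A_t$, and let $j<t$. A free group of $A_j$ has a member containing an anchor, and this member must be $A_{j+1}$. So every group of $A_j$, free or not, is visible from $x$.

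The set $A_j^-$ is the union of $A_j^\circ$ and the classes of the closed active children of $A_j$. Each of these sets belongs to $\mathcal A(x)$ and carries a single label. Hence $S_c\cap(A_0\setminus A_t)\in\mathcal A(x)$. It has the form (3) with $Y=S_c$, so it is a piece at $x$.

*The set $S_c\cap A^-$, where $A=A_t$ and $c\ne\ell(A)$.* This is the disjoint union of the sets $S_c\cap K\cap A^-$, over the at most $h$ groups $K$ of $A$. Fix $K$, and choose an anchor $x$ from which $K$ and $A$ are visible. The set $S_c\cap K\cap A^-$ is a union of classes of closed members of $K$, so it belongs to $\mathcal A(x)$.

Let $Y$ be the union of the runs of label $c$ that meet $K$. Within $A$, each such run lies in pairwise linked active children. Thus $A\cap Y=S_c\cap K$. The group $K$ has at most $k$ open members, because each contains an anchor. Removing them gives the form (3), so $S_c\cap K\cap A^-$ is a piece at $x$.

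*The remaining label $c=\ell(A)$.* Use the identity
$$\mathbf 1_{S_c\cap A^-}=\mathbf 1_A-\sum_{C\text{ open child of }A}\mathbf 1_C-\sum_{c'\ne c}\mathbf 1_{S_{c'}\cap A^-}.$$
Every open cluster is a piece at any anchor it contains, and $A$ has at most $k$ open children. This proves the first statement.

Finally, suppose two consecutive vertices share a cell for every anchor. Then every piece at an anchor contains both or neither, so they have the same label. This proves the second statement. ∎

## 5. From $k$ anchors to $k-1$ choices

### A light side

We use the perturbation of [LV]. Let $w^*(e)=w(e)+\rho(e)/(kn^2R)$, where the $\rho(e)$ are independent and uniform in $[R]$. The total added weight is less than $1/(2k)$. Write $d^*$ and $\lambda^*$ for boundaries and the optimum under $w^*$.

From now on, $\phi$ is a minimum $k$-cut for $w^*$. By integrality, it is also minimum for $w$.

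Since $G$ is connected and $k\ge3$, two sides of a $k$-cut have different sets of boundary edges. Their $d^*$-values therefore agree with probability at most $1/R$. Take $R$ to be a sufficiently large multiple of $n^k$. By (T4) and a union bound, with probability at least $1/2$ no minimum $k$-cut for $w$ has two sides of equal $d^*$-value.

Call a nonempty proper subset $S\subset V$ *light* if $d^*(S)<2\lambda^*/k$. The $d^*$-values of the sides of $\phi$ sum to $2\lambda^*$, so on the good event $\phi$ has a light side. Integrality also gives
$$d(S)<2\lambda/k\ \Longrightarrow\ S\text{ is light}\ \Longrightarrow\ d(S)\le2\lambda/k. \tag{6}$$

We apply Lemma 5 independently, with the original weights $w$. Assume from now on that (A) holds, that $\phi$ is regular, and that $\phi$ has a light side. This happens with probability at least $1/4$.

**Lemma 8.** In time $\tilde O(n^2)$ we can compute a list $\mathcal L$ of $O(n)$ sets, each a union of at most $h$ intervals, that contains every light union of sides of $\phi$.

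*Proof.* Such a union defines a regular labeling with two labels. By (6) and (1), its weight is less than $3\theta$, so it has at most two anchors $x,x'$. By Lemma 7, all its runs start in $\Gamma(x)\cup\Gamma(x')$.

There are fewer than $2n$ clusters. For every pair $x,x'$, allowing $x=x'$, enumerate the nonempty proper subsets whose indicator has at most $h$ runs, all starting in $\Gamma(x)\cup\Gamma(x')$. This gives $\tilde O(n^2)$ sets.

Remove duplicates by sorting, and evaluate $d^*$ by prefix sums. By (T4) for $w^*$, there are at most $c_kn$ light sets, for a constant $c_k$. Keep the $c_kn$ candidates of smallest $d^*$-value. No light candidate is discarded. ∎

### Sites

A set $S$ *splits* a cluster if the cluster meets both $S$ and its complement. A *site* is one of the following:

- a set $\{x\}$ consisting of one cluster;
- a pair $\{x,x'\}$ of clusters, both split by some $S\in\mathcal L$ that splits at most $L^2$ clusters.

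There are $\tilde O(n)$ sites. They can be listed in time $\tilde O(n^2)$ by comparing the intervals of each $S\in\mathcal L$ with those of each cluster.

Sites $\sigma_1,\dots,\sigma_r$ *cover* $\phi$ if their union contains a member of every tip of $\phi$.

Call $\phi$ *degenerate* if one of its sides is a union of base classes. To handle this case, try each of the $O(1)$ nonempty unions $S$ of base classes with $|V\setminus S|\ge k-1$. Recursively find a minimum $(k-1)$-cut of $G-S$, and add $S$ as a side. We may therefore assume that $\phi$ is not degenerate.

**Lemma 9.** If $\phi$ has $k$ tips, then two of them form a site. In all cases, some $r=k-1$ sites cover $\phi$.

*Proof.* Suppose there are $k$ tips. By Lemma 6, they are disjoint clusters, each containing cut edges of weight at least $\theta$. Let $S$ be a light side of $\phi$. If $S$ splits at most one tip, then (2) gives
$$d(S)\le\lambda-(k-1)\theta<\theta'.$$
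By Lemma 4(a), $\phi$ would be degenerate. Thus $S$ splits at least two tips.

By (C) and laminarity, every cluster split by $S$ contains a marked cluster. Hence $S$ splits at most $L^2$ clusters. Since $S\in\mathcal L$, those two tips form a site. Use single-cluster sites for the other $k-2$ tips.

If there are at most $r$ tips, use one site for each anchor, and add copies of $\{V\}$ as needed. ∎

## 6. The reduction to weighted clique

**Lemma 10.** Let $\mathcal S_1,\dots,\mathcal S_r$ be sets of sites. In time $\tilde O(n^2)$ we can construct $O(1)$ edge-weighted $r$-partite graphs with these properties:

1. Part $i$ has $\tilde O(|\mathcal S_i|)$ vertices. All weights are integers of absolute value $\tilde O(\theta)$.
2. Every $r$-clique of weight $t$ yields a $k$-cut of $G$ of weight at most $t$.
3. If some sites $\sigma_i\in\mathcal S_i$ cover $\phi$, then one of the graphs has an $r$-clique of weight $\lambda$.

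*Proof.* Let $u_1,\dots,u_r$ be the standard basis of $\mathbb Z^r$, and put $u_k=0$. For $y\in\mathbb Z^r$ and $f:V\to\mathbb Z^r$, define
$$q(y)=\frac12\Big(\sum_c y_c^2+\Big(\sum_c y_c\Big)^2\Big),\qquad
\mathcal E(f)=\sum_{vv'\in E}w(vv')\,q\big(f(v)-f(v')\big).$$

The form $q$ is integer-valued and positive definite, so $q(y)\ge1$ for $y\ne0$. Thus the partition of $V$ into level sets of $f$ has weight at most $\mathcal E(f)$. Also $q(u_c-u_{c'})=1$ for $c\ne c'$. So the function $f_\phi(v)=u_{\phi(v)}$ has $\mathcal E(f_\phi)=\lambda$.

*Items.* An *item* at a site $\sigma$ is a tuple $(z,v_1,\dots,v_k)$ such that:

- $z:V\to\mathbb Z^r$, and each coordinate of $z$ is a signed sum of at most $b$ indicators of pieces at clusters of $\sigma$;
- each $v_c$ belongs to $\bigcup_{x\in\sigma}\Gamma(x)$.

Each site has $\tilde O(1)$ items. The vertices $v_c$ will certify that a sum of functions takes $k$ different values.

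*Graphs.* A *pattern* consists of a map $o:[k]\to[r]$ and vectors $y_{i,c}\in\{-b,\dots,b\}^r$, for $i\in[r]$ and $c\in[k]$, with $\sum_i y_{i,c}=u_c$. There are $O(1)$ patterns, and we build one graph for each.

Part $i$ consists of the items at sites of $\mathcal S_i$ that satisfy $z(v_c)=y_{i,c}$ whenever $o(c)=i$. Join an item $(z,v_1,\dots,v_k)$ in part $i$ to an item $(z',v'_1,\dots,v'_k)$ in part $j\ne i$ if
$$z'(v_c)=y_{j,c}\ \text{ whenever }o(c)=i,\qquad z(v'_c)=y_{i,c}\ \text{ whenever }o(c)=j.$$

Give this edge the weight $\mathcal E(z+z')-\mathcal E(z)-\mathcal E(z')$. In addition, for each item in part $i$, add its value $\mathcal E(z)$ to all its edges to part $i+1$, with indices modulo $r$. Since $\mathcal E$ is a quadratic form, an $r$-clique with functions $z_1,\dots,z_r$ has weight exactly $\mathcal E(z_1+\dots+z_r)$.

*Property 1.* Each $z$ has bounded entries and changes only across the boundary edges of $O(1)$ pieces. So all weights are $\tilde O(\theta)$ in absolute value. Each $z$ is piecewise constant on $\tilde O(1)$ intervals, so prefix sums give each weight in time $\tilde O(1)$.

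*Property 2.* Given a clique, put $f=\sum_i z_i$. At the vertex $v_c$ of its item in part $o(c)$, the function $f$ equals $\sum_i y_{i,c}=u_c$. So $f$ has at least $k$ level sets. Merging them gives a $k$-cut of weight at most $\mathcal E(f)$.

*Property 3.* Choose the anchors of $\phi$ within the covering sites. The coordinates of $f_\phi$ are indicators of sides. Apply Lemma 7, and assign each piece to a site containing its anchor. This gives $f_\phi=z_1+\dots+z_r$, where $z_i$ is of the required form for $\sigma_i$.

By the same lemma, the first vertex of side $c$ lies in $\Gamma(x)$ for an anchor $x$. Choose $o(c)$ so that $x\in\sigma_{o(c)}$, and use this vertex as $v_c$ in that item. Let $y_{i,c}$ be the value of $z_i$ at this vertex. Fill the unused vertex entries arbitrarily. For this pattern, the items form a clique of weight $\lambda$. ∎

**Proof of Theorem 2.** Apply Lemma 10 with every $\mathcal S_i$ equal to the set of all sites. By Lemma 9, a lightest clique in the resulting graphs gives a minimum $k$-cut. The weight bound holds because $\theta\le\Delta$.

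The parts have $\tilde O(n)$ vertices. Split each into $\tilde O(1)$ blocks of size at most $n$, and try all combinations of blocks.

The recursion for disconnected and degenerate instances has depth at most $k$ and makes $\tilde O(1)$ calls in total. Its smaller clique problems become $r$-clique problems by adding parts that consist of one universal vertex with edges of weight zero. ∎

**Bundling** [NP, EG]. For $r\ge3$, divide the $r$ parts of a weighted $r$-partite graph into three bundles of $r_1,r_2,r_3$ parts. Form a tripartite graph whose vertices are the cliques using one vertex from each part of a bundle. Join two of them if their union is a clique.

Give each edge the total weight between its two cliques. Also add the internal weight of each clique to its edges toward the next bundle, cyclically. Triangles now correspond to $r$-cliques of the same weight.

**Proof of Corollary 3.** By [AV, Corollary 39], a minimum-weight $r$-clique in a complete $r$-partite graph with parts of size $n$ and polynomially bounded integer weights can be found in time $O(n^{r-\varepsilon_T\lfloor r/3\rfloor})$. Give missing edges a large weight and apply Theorem 2. This proves the first statement.

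For the second, bundle each instance and compute a $(\min,+)$ product. With entries of absolute value $\tilde O(\Delta)$, this takes time $O(\Delta n^{\Phi(r)+\eta})$; see [Zw]. ∎

## 7. Simple graphs: proof of Theorem 1

Now let $G$ be simple, and let $k\ge4$. Then $\theta\le n$.

Call a cluster *big* if it has at least $\epsilon\theta/L$ vertices. In particular, $V$ is big. The cluster sizes sum to at most $Ln$, so there are $\tilde O(n/\theta)$ big clusters. Call a tip of $\phi$ *small* if it has no big member.

**Lemma 11.** No cluster tip is small. If $K$ is a small group tip of a cluster $A$, then every $v\in U_K$:

- has degree at least $\theta'$;
- has at most $2\epsilon\theta$ neighbors outside $A^\circ$;
- forms a singleton side of $\phi$.

*Proof.* By Lemma 4(a), every non-base vertex has degree at least $\theta'$.

Let $C$ be a cluster that is not big. Each non-base vertex of $C$ has at least $\theta/2$ neighbors outside $C$. Since $d(C)\le L\theta$, we get $|C|\le2L+k\le3L$. So the number of edges inside $C$ is at most $|C|^2\le3\epsilon\theta<\theta$. Thus $C$ is closed and is not a cluster tip.

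A small group tip $K$ has at most $L$ members, and so has fewer than $\epsilon\theta$ vertices. It contains no base vertex. Together with (4), this gives the first two properties.

Relabeling $v$ with $\ell(A)$ therefore lowers the weight by at least $\theta'-4\epsilon\theta>0$. If the side of $v$ had another vertex, the result would be a lighter $k$-cut. ∎

The algorithm runs both procedures below. One of them finds a minimum $k$-cut.

### Case 1: at most $k-3$ tips are small

We claim that $\phi$ is covered by $r$ sites of which at least two consist of a single big cluster.

If there are at most $r$ tips, choose a big anchor for each tip that is not small, and add copies of $\{V\}$ until there are $r$ sites. At least $r-(k-3)=2$ of these sites are big. If there are $k$ tips, they are all big clusters by Lemmas 6 and 11. The cover in Lemma 9 then has $k-2\ge2$ single-cluster sites. This proves the claim.

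Apply Lemma 10 with $\mathcal S_1=\mathcal S_2=\{\{x\}:x\text{ is big}\}$, and with all sites allowed in the other parts. Bundle each graph, putting part 1 in the first bundle and part 2 in the second. We obtain tripartite graphs with parts $X,Y,Z$, where
$$|X|=\tilde O(n^{r_1}/\theta),\qquad |Y|=\tilde O(n^{r_2}/\theta),\qquad |Z|=\tilde O(n^{r_3}).$$
Their integer weights have absolute value at most some $W=\tilde O(\theta)$.

To test for a triangle of weight at most $t$, we store partial sums in the first two parts. Build an unweighted graph with parts
$$X\times\{-2W,\dots,2W\},\qquad Y\times\{-W,\dots,W\},\qquad Z.$$
Its edges are as follows:

- Join $(y,s')$ to $z$ if $yz$ is an edge of weight $s'$.
- Join $(x,s)$ to $(y,s')$ if $xy$ is an edge of weight $s-s'$.
- Join $(x,s)$ to $z$ if $xz$ is an edge of weight at most $t-s$.

Its triangles correspond exactly to the original triangles of weight at most $t$. Its parts have sizes $\tilde O(n^{r_1})$, $\tilde O(n^{r_2})$ and $\tilde O(n^{r_3})$. Binary search on $t$ finds the minimum weight.

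### Case 2: at least $k-2$ tips are small

Put $p=k-2=r-1$. Choose small tips $K_1,\dots,K_p$, where $K_j$ is a group of $A_j$, and choose $v_j\in U_{K_j}$. Put $I=\{v_1,\dots,v_p\}$. By Lemma 11, each $v_j$ is a singleton side.

Each $A_j^\circ$ is nonempty by Lemma 11, and is disjoint from $I$ by Lemma 6(b). So $\ell(A_j)$ is the label of one of the two other sides of $\phi$.

Relabel each $v_j$ with $\ell(A_j)$, one at a time. The labels on the sets $A_j^\circ$ never change, so each step lowers the weight by at least $\theta'-4\epsilon\theta$. The result is a bipartition $(S,V\setminus S)$ in which $S$ is a union of sides of $\phi$. Using (1) and $k\theta=(k-1)\theta'$,
$$d(S)\le\lambda-(k-2)(\theta'-4\epsilon\theta)\le\theta'+7\epsilon k\theta<2\theta<2\lambda/k.$$
By (6) and Lemma 8, $S\in\mathcal L$.

Thus $\phi$ is obtained from a bipartition in $\mathcal L$ by making $p$ vertices singletons, without emptying either side. Let $g_S(v)$ be the number of neighbors of $v$ on its own side of $(S,V\setminus S)$. Any cut obtained in this way has weight
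$$d(S)+\sum_{v\in I}g_S(v)-e(I\cap S)-e(I\setminus S), \tag{7}$$
where $e(\cdot)$ counts internal edges.

Define the *rank* of $v$, with respect to $S$, as the number of distinct values of $g_S$ on its side that are smaller than $g_S(v)$. For the pair $(S,I)$ giving $\phi$, every $v\in I$ has rank at most $2p-2$.

To see this, let $u\notin I$ be on the same side as $v$. Exchanging $v$ for $u$ gives another $k$-cut, and changes (7) by at most $g_S(u)-g_S(v)+p-1$. Optimality gives $g_S(u)\ge g_S(v)-(p-1)$. So vertices outside $I$ contribute at most $p-1$ smaller values. The other vertices of $I$ contribute at most $p-1$ more.

All values $g_S(v)$ and all ranks, for $S\in\mathcal L$ and $v\in V$, can be computed in time $\tilde O(n^2)$ by prefix sums and sorting.

Now guess the side and rank of each $v_j$, and which pairs $v_i,v_j$ are adjacent. There are $O(1)$ guesses. Once a guess is fixed, (7) depends only on $S$. For a threshold $t$, construct an unweighted $r$-partite graph:

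- Part $0$ consists of those $S\in\mathcal L$ for which the guessed ranks exist, neither side would be emptied, and (7) is at most $t$.
- Parts $1,\dots,p$ are copies of $V$.
- Join $S$ to $v$ in part $j$ if $v$ has the side and rank guessed for $v_j$.
- Join vertices in parts $i,j\ge1$ if they are distinct in $G$ and their adjacency agrees with the guess.

The $r$-cliques of this graph are exactly the choices $(S,v_1,\dots,v_p)$ that match the guess and give a $k$-cut of weight at most $t$. Bundling gives a triangle instance with parts of sizes $O(n^{r_1})$, $O(n^{r_2})$ and $O(n^{r_3})$. Again we binary search on $t$.

### Running time

Both cases produce $\tilde O(1)$ unweighted triangle instances, each constructed in time $\tilde O(n^{r_2+r_3})$. Splitting their parts into blocks gives the sizes stated in Theorem 1. A triangle can be recovered with $O(\log n)$ detection calls, by repeatedly halving the parts.

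The preprocessing takes time $\tilde O(n^2)$, and $r_2+r_3\ge2$. The numbers $r_i$ are nondecreasing in $k$, so recursive calls with parameter at least $4$ obey the same bounds. Calls with parameter $3$ take time $\tilde O(n^2)$ by Theorem 2, since a lightest $2$-clique is a lightest edge.

Finally, each triangle instance is solved by one rectangular matrix product, in time $O(n^{\Phi(r)+\eta})$. ∎

## 8. The converse reductions

For completeness, we recall the known reductions from clique problems; see [GLL, Li].

Let $H$ have $n\ge r$ vertices, nonnegative integer edge weights, and weighted degrees less than an integer $D_0$. Put $D=kD_0$. Add a vertex $z$, and join it to each vertex $v$ by an edge of weight $D-d_H(v)$.

Making the vertices of an $r$-set $I\subseteq V(H)$ singletons costs $rD-w(E(H[I]))$. Every other $k$-cut separates at least $k$ vertices from $z$, and so costs more than $k(D-D_0)=rD$. Therefore
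$$\lambda_k=rD-\max_{|I|=r}w(E(H[I])).$$

Minimum-Weight $r$-Clique reduces to this maximization: negate the weights and add a sufficiently large common number to every edge that is present. Together with Theorem 2, this shows that weighted Minimum $k$-Cut and Minimum-Weight $(k-1)$-Clique have the same randomized complexity, up to polylogarithmic factors.

If $H$ is simple, take $D_0=n$ and replace $z$ by a clique on $kD$ vertices. Join each $v$ to $D-d_H(v)$ vertices of that clique. Splitting the clique costs at least $kD-1>rD$, so the same formula for $\lambda_k$ holds. The new graph is simple and has $O(n)$ vertices. Hence an exponent below $\Phi(k-1)$ for Minimum $k$-Cut on simple graphs would give an exponent below $\Phi(k-1)$ for $(k-1)$-clique detection.
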